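\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Lk}{\mathcal{L}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title[Dilates of real sequences]{The metric discrepancy of arbitrary real sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\lambda_1\le\lambda_2\le\dots$ be any real numbers, and let $\En_N$ count the pairs among the first $N$ that lie within distance $1$. We show that for almost every $x$ the unnormalized discrepancy of $\lambda_1x,\dots,\lambda_Nx$ modulo one is $O(\En_N^{1/2}(\log N)^{1/2+\varepsilon})$. For real sequences with gaps bounded below, this lowers the exponent $3/2$ of Baker and of Haili and Nair to $1/2$, which is best possible. We also prove a form of G\'al's theorem in which the frequencies are real and the supremum over functions of bounded variation is taken inside the integral. In place of GCD sums we use a convexity principle for dilation by primes, together with the recently established zero-free half-plane for Dirichlet $L$-functions.
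\end{abstract}

\maketitle

\section{Introduction}

Let $\lambda_1\le\lambda_2\le\dots$ be real numbers and put
$$
\Delta_N(x):=\sup_I\Big|\#\{k\le N:\lambda_kx\in I \bmod 1\}-N|I|\Big|,
$$
where $I$ runs over the arcs of $\mathbb R/\Z$. In 1916 Weyl \cite{Weyl} proved, under a mild growth condition, that $\Delta_N(x)=o(N)$ for almost all $x$. Finding the correct rate in this theorem is one of the oldest problems of metric number theory.

Erd\H os and Koksma \cite{EK} and Cassels \cite{Cassels} showed that if the gaps $\lambda_{k+1}-\lambda_k$ are bounded below by a positive constant, then
\begin{equation}\label{classical}
\Delta_N(x)\ll \sqrt N(\log N)^{\theta+\varepsilon}\qquad\text{for almost all }x,
\end{equation}
with $\theta=5/2$. Baker \cite{Baker} obtained $\theta=3/2$ for integer sequences in 1981, and Haili and Nair \cite{HN} did the same for real sequences. Berkes and Philipp \cite{BP} found a sequence for which no $\theta<1/2$ is possible. See \cite{ABT} for a discussion of the gap between these exponents.

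Our main result applies to every nondecreasing real sequence. Write
$$
\En_N:=\#\{(k,l):k,l\le N,\ |\lambda_k-\lambda_l|\le1\}.
$$

\begin{theorem}\label{thm:ae}
For every $\varepsilon>0$ and almost every real $x$,
$$
\Delta_N(x)\ll \En_N^{1/2}(\log N)^{1/2+\varepsilon}.
$$
\end{theorem}

Weyl's growth condition gives $\En_N\ll N^2(\log N)^{-1-\delta}$ for some $\delta>0$, so Theorem \ref{thm:ae} contains his theorem. At the other extreme, when $\En_N\ll N$, it determines the exponent in \eqref{classical}.

\begin{corollary}\label{cor:gaps}
The bound \eqref{classical} holds with $\theta=1/2$ for every real sequence with $\inf_k(\lambda_{k+1}-\lambda_k)>0$. No smaller $\theta$ has this property.
\end{corollary}

For \emph{integer} frequencies and one \emph{fixed} arc, the exponent $1/2$ comes from G\'al's theorem on GCD sums \cite{Gal} and its refinements by Aistleitner, Berkes and Seip \cite{ABS} and by Lewko and Radziwi\l\l{} \cite{LR}. The last paper shows that if $f$ has mean zero and bounded variation, and the $n_k$ are distinct positive integers, then
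\begin{equation}\label{gal}
\int_0^1\Big|\sum_{k\le N}c_kf(n_kx)\Big|^2dx\ll(\log\log N)^2\sum_{k\le N}|c_k|^2 .
\end{equation}
Both restrictions matter for that method. The integral is no longer governed by a GCD sum if $f$ depends on $x$, or if the frequencies are real.

We remove both restrictions, at the cost of a power of $\log\log N$. For a measure $\mu=\sum_{k\le N}c_k\delta_{\lambda_k}$ with $c_k\ge0$, let
$$
\Delta_\mu(x):=\sup_I\Big|\int\big(\one_I(\lambda x)-|I|\big)\,d\mu(\lambda)\Big|.
$$
In the next three statements $0<a<b$ are fixed, $N\ge16$, and $C$ is an absolute constant.

\begin{theorem}\label{thm:gal}
For all real $\lambda_1,\dots,\lambda_N$ and all $c_k\ge0$,
$$
\int_a^b\Delta_\mu(x)^2dx\ll(\log\log N)^C\sum_{|\lambda_k-\lambda_l|\le1}c_kc_l .
$$
\end{theorem}

\begin{corollary}\label{cor:bv}
If $|\lambda_k-\lambda_l|\ge1$ for $k\ne l$, then for all complex $c_k$,
$$
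\int_a^b\sup_f\Big|\sum_{k\le N}c_kf(\lambda_kx)\Big|^2dx\ll(\log\log N)^C\sum_{k\le N}|c_k|^2,
$$
where $f$ runs over the $1$-periodic functions of mean zero and variation at most $1$.
\end{corollary}

The Erd\H os--Tur\'an inequality gives these bounds with $(\log N)^2$ in place of $(\log\log N)^C$. Since \eqref{gal} is sharp, $C$ must be at least $2$. We have not tried to make it small. Theorem \ref{thm:ae} is deduced from the following maximal inequality.

\begin{theorem}\label{thm:max}
For every $\varepsilon>0$ and every nondecreasing real sequence,
$$
\int_a^b\max_{M\le N}\Delta_M(x)^2dx\ll_\varepsilon \En_N(\log N)^\varepsilon .
$$
\end{theorem}

We describe the idea. The discrepancy at one scale is $\sup_t|H(x,t)|$, where $H$ is a piece of the Fourier series of a sum of sawtooth functions. Taking a prime factor out of the Fourier index expresses $H$ through the operator $UH(x,t)=\E_pH(px,pt)$. We need a saving from a single application of $U$, but can see one directly only after about $\log N$ applications. If $t$ were fixed at $0$, then $U$ would be a normal operator, $\log\|U^lH\|$ would be convex in $l$, and the late saving would imply the early one. Most of the paper shows that enough of this convexity survives the supremum over $t$.

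Following a frequency $t$ through repeated division by primes is an idea from the work on Fourier uniformity of Matom\"aki, Radziwi\l\l{} and Tao \cite{MRT}, Walsh \cite{W1,W2} and Pilatte \cite{Pilatte}. In particular, the four-cycles in Lemma \ref{lem:mid} are a version of Walsh's contagion argument. Our lifting (Proposition \ref{prop:lift}) is of a different kind, in that it preserves cancellation between paths of different lengths. In Theorem \ref{thm:max} we divide the Fourier indices between Carleson's theorem and a Rademacher--Menshov argument, as in \cite{ABS,LR}. The only non-classical result that we quote is the zero-free half-plane of \cite{OAI}. It is used once, in Lemma \ref{lem:W}.

\section{Notation}

We write $\T=\mathbb R/\Z$, $e(t)=e^{2\pi it}$, and $|t|_\T$ for the distance from $t$ to $\Z$. The letter $p$ denotes a prime, and $\Omega(q)$ counts prime factors with multiplicity. Measures $\mu$ are finite sums of positive point masses, and
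$$
\mu_i:=\mu([i,i+1)),\qquad \widehat\mu(y):=\int e(\lambda y)\,d\mu(\lambda).
$$
We fix a smooth $\phi\ge0$, supported in $[1/2,2]$, with $\sum_{i\in\Z}\phi(2^iy)=1$ for $y>0$. We also fix a Schwartz function $\Upsilon\ge0$ with $\Upsilon\ge1$ on $[1/4,4]$ and $\widehat\Upsilon$ supported in $[-1,1]$.

In Sections \ref{sec:model}--\ref{sec:sieve}, $N$ is a sufficiently large real number and
$$
L:=\log N,\qquad \beta:=(\log L)^{-2},\qquad \gamma:=\beta^{30}.
$$
All choices from finite sets are made by a fixed rule, so that they are measurable.

\section{The space of dilates}\label{sec:model}

Call $\mu$ \emph{flat} if at most $N$ of the $\mu_i$ are nonzero, $\sum\mu_i^2\le1$, and $\max\mu_i\le N^{-1/20}$. A flat measure has mass at most $\sqrt N$. Inserting $\Upsilon$ and expanding the square gives
\begin{equation}\label{mv}
\int_{1/4}^4|\widehat\mu(Jy)|^2dy\ll1\qquad(J\ge1).
\end{equation}

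We work on $(0,\infty)\times\T$ with the measure $dx\,dt/x^2$, the bilinear pairing $\langle F,f\rangle=\int Ff$, and the $L^2$ norm $\|\cdot\|$. The fibre over $x$ carries the measure $dt/x$. We write $f_x=f(x,\cdot)$ and
$$
\|f\|_{2,q}:=\Big(\int_0^\infty\|f_x\|_q^2\,\frac{dx}x\Big)^{1/2},
$$
with a true supremum when $q=\infty$. For an integer $d\ge1$ put
$$
U_df(x,t):=f(dx,dt),\qquad A_df(x,t):=\sum_{d\tau=t}f(x/d,\tau).
$$
We call the $d$ points $(x/d,\tau)$ in the last sum the \emph{$d$-parents} of $(x,t)$. The map $(x,t)\mapsto(dx,dt)$ is locally measure preserving, so $\langle F,U_df\rangle=\langle A_dF,f\rangle$. Both families are multiplicative in $d$, and $A_d$ commutes with $U_{d'}$ when $(d,d')=1$. Moreover $U_d$ preserves $\|\cdot\|_{2,\infty}$, and $U_dA_df(x,t)=\sum_{a\bmod d}f(x,t+a/d)$. In particular
\begin{equation}\label{mono}
\|A_dg\|\ge\|g\|\qquad(g\ge0).
\end{equation}

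Divide the fibre over $x$ into $\lceil1/x\rceil$ equal half-open arcs, called \emph{cells}. A measurable set $V$ is \emph{$R$-sparse} if each fibre $V_x$ is a union of at most $R$ cells. Define the norm
$$
\tn f:=\sup\{R^{-\gamma}\|f\one_V\|:\ R\ge1,\ V\text{ is $R$-sparse}\}.
$$
Suppose that $f$ is supported in $x\le1$ and that each $f_x$ is a trigonometric polynomial of degree at most $2/x$. Convolution with the de la Vall\'ee Poussin kernel shows that, for each cell $c$,
$$
\sup_c|f_x|^2\ll\sum_{\nu\in\Z}\frac1{1+\nu^2}\int_{c_\nu}|f_x|^2\frac{dt}x,
$$
where $c_\nu$ is $c$ shifted by $\nu$ cells. Let $V$ consist, in each fibre, of the $R$ cells on which this supremum is largest. Summing over these cells gives
\begin{equation}\label{peaks}
\|f\|_{2,\infty}\ll\tn f,\qquad \|f\one_{V^c}\|_{2,\infty}\ll R^{\gamma-1/2}\tn f .
\end{equation}

Let $\mu$ be flat, let $1\le J\le N$ and $2\le X\le N$, and let $|b_m|\le1$. The functions of interest are
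\begin{equation}\label{defH}
H(x,t):=\phi(Xx)\sum_{m\ge1}\frac{b_m}m\,\phi(mx)\,\widehat\mu(Jmx)\,e(-mt).
\end{equation}
By Parseval's identity and \eqref{mv},
\begin{equation}\label{L2H}
\tn H^2\le\|H\|^2\ll\sum_{X/4\le m\le4X}\frac{|b_m|^2}m\ll1 .
\end{equation}
Let $\pi$ be the probability measure on the primes in $(P,2P]$ with $\pi(p)$ proportional to $1/p$, and let $U:=\sum_p\pi(p)U_p$. The following is our key estimate.

\begin{proposition}\label{prop:key}
If $\log P\ge\beta^{-100}$ and $\log X\ge\beta^{-36}\log P$, then
$$
\tn{UH}\ll\beta\,\big(\tn H+L^{-10}\big).
$$
\end{proposition}

The hypotheses of Proposition \ref{prop:key} remain in force until the end of Section \ref{sec:key}. They imply that $P$ exceeds any fixed power of $L$, that $P\le N^{1/200}$, and that $\pi(p)\le L/(2p)$.

\section{The distribution of long products}

Put $l_1:=\lfloor\beta^{50}L\rfloor$. For $l_1\le l\le2l_1$, the number $P^l$ exceeds any fixed power of $N$, while $l!\,L^l\le N$. We use the following theorem of \cite{OAI}; see also \cite{Liu}.

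\begin{proposition}\label{prop:qrh}
No Dirichlet $L$-function, including $\zeta(s)$, has a zero with $\Re s>7/8$.
\end{proposition}

By the usual application of Perron's formula, it follows that for every character $\chi$ modulo $q$, all real $\tau$ and all $y\ge2$,
\begin{equation}\label{primes}
\sum_{p\le y}\chi(p)p^{i\tau}\log p\ll\frac y{1+|\tau|}+y^{9/10}\log^2\big(qy(2+|\tau|)\big).
\end{equation}

\begin{lemma}\label{lem:W}
Let $l_1\le l\le2l_1$, and let $d$ be a product of $l$ independent primes with law $\pi$. Let $g$ be supported in $[1/2,2]$, with $g^{(k)}\ll_k1$ for all $k\ge0$, and let $P^l/2\le Z\le2(2P)^l$. Then
$$
W(\theta):=\E\, g(d/Z)e(d\theta)\ll 1/N,
$$
unless $\theta$ is within $N^{1/100}/Z$ of a rational with denominator at most $N^8$.
\end{lemma}

\begin{proof}
By Dirichlet's theorem, $\theta=a/q+\xi/Z$ with $(a,q)=1$, $q\le Z/N^8$ and $|\xi|\le N^8/q$.

Suppose that $q>N^8$. Write $d=d_1d_2$, where each factor contains at least $l/3$ of the primes. Each $d_i$ takes a given value $v$ with probability at most $N/v$. Partial summation and Vinogradov's bilinear estimate \cite[Chapter 13]{IK} give
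$$
W(\theta)\ll N^2\big(1/q+q/Z+P^{-l/3}\big)^{1/2}(\log Z)^2\ll1/N .
$$

Now suppose that $q\le N^8$ and $N^{1/100}<|\xi|\le N^8$. The probability that more than half of the primes divide $q$ is at most $2^l(L^2/P)^{l/2}\le1/N$. Condition on which of the primes divide $q$ and on their values. We may then write $d=d_0d'$, where $d_0$ is fixed and $d'$ is a product of at least $l/2$ independent primes not dividing $q$. Expand
$$
e(ad_0d'/q)=\sum_{\chi\bmod q}c_\chi\chi(d'),\qquad g(y)e(\xi y)=\int\widetilde g(\tau)y^{i\tau}d\tau ,
$$
where $|c_\chi|\le1$ and $\widetilde g\ll1$. Integration by parts gives $\widetilde g(\tau)\ll N^{-20}$ for $|\tau|\le N^{1/200}$, and $\widetilde g(\tau)\ll N^{16}\tau^{-2}$ for $|\tau|\ge N^{100}$. For the remaining $\tau$ we have $|\tau|\ge P$, so by \eqref{primes} each prime in $d'$ satisfies $|\E\chi(p)p^{i\tau}|\le P^{-1/20}$. These $\tau$ contribute $O(N^{108}P^{-l/40})$, and the lemma follows.
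\end{proof}

Write $H_l:=U^lH$. This function is supported in
\begin{equation}\label{supp}
(2X)^{-1}(2P)^{-l}\le x\le2X^{-1}P^{-l},
\end{equation}
and its frequencies in $t$ satisfy $0<|j|\le2/x$. For $l\le2l_1$ this forces $x\ge e^{-L^2}$.

\begin{lemma}\label{lem:top}
We have $\|H_l\|\ll L^{2l}$ for $0\le l\le2l_1$, and $\|H_l\|_{2,\infty}\le N^{-1/30}$ for $l_1\le l\le2l_1$.
\end{lemma}

\begin{proof}
The $j$-th Fourier coefficient of $H_{l+1}(x,\cdot)$ is $\sum_{p\mid j}\pi(p)\widehat{H_l}(px,j/p)$, and this sum has at most $L^3$ terms. By Cauchy--Schwarz and Parseval,
$$
\|H_{l+1}\|^2\le L^3\sum_pp\,\pi(p)^2\|H_l\|^2\le L^4\|H_l\|^2 .
$$
This proves the first claim.

For the second, note that
$$
H_l(x,t)=\sum_{X/4\le m\le4X}\frac{b_m}m\int W(\lambda J/Z-mt)\,d\mu(\lambda),
$$
where $Z=1/(mx)$ and $g(y)=\phi(y)\phi(yX/m)$. Fix $m$. Only the $Z$ allowed in Lemma \ref{lem:W} matter, and they fill $O(l)$ dyadic intervals. Put $\delta=N^2P^{-l}$. Call $Z$ exceptional if, for some $i,i'$ with $\mu_i\mu_{i'}\neq0$, the number $(i-i')J/Z$ is within $\delta$ of a nonzero rational with denominator at most $N^{16}$. In any dyadic interval the $\delta$-neighbourhood of these rationals has logarithmic measure $O(N^{48}\delta)$. Hence the exceptional $Z$ have logarithmic measure $O(N^{-2})$. For them we bound the integral by $O(\sqrt N)$.

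Let $Z$ be non-exceptional and let $t$ be arbitrary. Suppose that Lemma \ref{lem:W} applies to neither of two atoms $\lambda,\lambda'$. Then $(\lambda-\lambda')J/Z$ is within $2N^{1/100}/Z$ of a rational with denominator at most $N^{16}$. This rational must be $0$, so $|\lambda-\lambda'|\le2N^{1/100}$. By flatness the integral is $O(N^{-1/2}+N^{1/100-1/20})$. It remains to integrate over $Z$ and sum over $m$.
\end{proof}

\section{Three lemmas on sparse sets}\label{sec:sparse}

Let $D\le n\le L$ be positive integers and put $Y:=(2P)^D$. Partition the primes of $(P,2P]$ into $n$ \emph{classes} with $\pi$-masses $w_i\in[1/(2n),2/n]$. A \emph{random prime} from a class has law $\pi$ conditioned on that class. It takes each value $p$ with probability at most $L^2/p$.

A \emph{random ratio} is a quotient of two products of independent random primes, at most $D$ in all, each from a prescribed class. A class may be used several times. There are at most $2^{3n}$ possible laws. For $r=a/b$ in lowest terms put $\Lk_r:=U_aA_b$, so that
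$$
\Lk_rf(x,t)=\sum_{bt'=at}f(xr,t').
$$
The transpose of $\Lk_r$ is $\Lk_{1/r}$. If $r$ and $r'$ use disjoint sets of classes, then $\Lk_r\Lk_{r'}=\Lk_{rr'}$. We say that $(x,t)$ is \emph{$r$-linked} to a set $V$ if $\Lk_r\one_V(x,t)>0$.

A set is \emph{admissible of size $R$} if it is $R$-sparse, $e^{10n}\le R\le P^D$, and it lies over $e^{-L^3}\le x\le Y^{-10}$. In this section $V$ is such a set, and $F,f\in L^2$ are supported on $V$. Put
$$
\eta:=\frac{\log R}{\log P},\qquad h:=\lfloor100\eta\rfloor,\qquad\text{so that}\qquad (L^3/P)^{h+1}\le R^{-50}.
$$
Multiplication by an integer $d\le Y^2$ is injective on each cell of $V$. Hence
\begin{equation}\label{triv}
\|(A_dF)_{dx}\|_2\le\sqrt R\,\|F_x\|_2\qquad(d\le Y^2).
\end{equation}

\begin{lemma}\label{lem:coin}
Fix $x$ and positive integers $a,b\le Y$. Let $g$ be a product of more than $h$, and at most $D$, independent random primes from distinct classes. With probability at least $1-R^{-40}$, there are no $t\in V_x$ and $t'\in V_{xa/b}$ such that $at-bt'$ has order exactly $g$ in $\T$.
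\end{lemma}

\begin{proof}
For each pair of cells, $at-bt'$ lies in an arc of length at most $2Y^{-9}$. This arc contains at most one fraction with denominator at most $Y$. So at most $R^2$ values of $g$ are excluded, and each has probability at most $R^{-50}$.
\end{proof}

\begin{lemma}\label{lem:ms}
If $d$ is a product of at most $D$ independent random primes and $r$ is a random ratio, then
$$
\E\big\|A_d|F|\big\|^2\ll L^{O(\eta)}\|F\|^2,\qquad \E\langle|F|,\Lk_r|f|\rangle\ll L^{O(\eta)}\|F\|\|f\|.
$$
\end{lemma}

\begin{proof}
The second bound follows from the first by \eqref{mono} and Cauchy--Schwarz, since $\langle|F|,\Lk_r|f|\rangle=\langle A_a|F|,A_b|f|\rangle$.

For the first, fix $x$. Let $t_c$ be the left endpoint of the cell $c$, and let $v_c$ be the $L^2$ norm of $F_x$ on $c$. The fibre over $x$ contributes to $\E\langle|F|,U_dA_d|F|\rangle$ at most
$$
\sum_{c,c'}v_cv_{c'}\sum_{q\le Y}\mathbb P(q\mid d)\,\#\{a\bmod q:\ (a,q)=1,\ |t_c-t_{c'}+a/q|_\T\le x\}.
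$$
We have $\mathbb P(q\mid d)\le L^{3\Omega(q)}/q$, and each pair $c,c'$ admits at most one fraction $a/q$. So the terms with $\Omega(q)>h$ contribute at most $R^{-49}\sum v_c^2$.

For the other terms, majorize the condition $|\cdot|_\T\le x$ by a multiple of a Fej\'er kernel, with degree at most $1/x$ and coefficients $O(x)$. Summing over all $a\bmod q$ gives the bound
$$
\ll L^{3h}\,x\sum_{|j|\le1/x}\Big|\sum_cv_ce(jt_c)\Big|^2\,\#\{q\le Y:\ q\mid j,\ \Omega(q)\le h\}.
$$
For $j\ne0$ the last count is $L^{O(h)}$, and Parseval's identity modulo $\lceil1/x\rceil$ bounds these terms by $O(L^{O(h)}\sum v_c^2)$. The term $j=0$ is at most $L^{3h}xRY\sum v_c^2$, and $xRY\le1$.
\end{proof}

The next lemma says that a path between two points of a sparse set nearly always stays inside a slightly larger sparse set.

\begin{lemma}\label{lem:mid}
There is an $R^{510}$-sparse set $V^+\supset V$, whose range of $x$ exceeds that of $V$ by at most a factor $Y$ at each end, with the following property. Let $r,r'$ be independent random ratios using disjoint sets of classes, and fix $x$. With probability at least $1-R^{-20}$, every point over $x$ that is both $r$-linked and $r'$-linked to $V$ lies in $V^+$.
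\end{lemma}

\begin{proof}
We need only consider $x$ within a factor $Y$ of the range of $V$, so $x\le Y^{-9}$. Number the cells in every fibre of $V$. Fix two indices and the laws of $r=a/b$ and $r'=a'/b'$. There are at most $R^2$ choices for the indices and $R$ for the laws.

Call $(r,r')$ an \emph{edge} if some $t$ over $x$ is linked to the chosen cell of $V_{xr}$ and to the chosen cell of $V_{xr'}$. Call any such $t$ a \emph{witness}, and select one witness $t(r,r')$ for each edge. Two points that are $r$-linked to the same cell differ by an element of $a^{-1}\Z$, up to an error of at most $x$.

Let $r_1,r_1'$ be independent copies of $r,r'$, with numerators $a_1,a_1'$. Suppose that $(r,r')$, $(r,r_1')$, $(r_1,r_1')$ and $(r_1,r')$ are edges, with witnesses $t_1,\dots,t_4$. The four successive differences $t_1-t_2,\dots,t_4-t_1$ are within $x$ of fractions $\rho_1,\dots,\rho_4$ with denominators $a,a_1',a_1,a'$. Since $4x<Y^{-4}$, we have $\sum\rho_i=0$ in $\T$. As $(aa_1,a'a_1')=1$, it follows that $\rho_1+\rho_3=\rho_2+\rho_4=0$. Therefore $t_1-t_3$ is within $2x$ of a fraction with denominator $(a,a_1)(a',a_1')$.

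The numerators $a,a_1$ divide independent products of at most $D$ random primes. Conditioning on the first product gives
$$
\E\,(a,a_1)^{1/2}\le(1+DL^2P^{-1/2})^D\le2 .
$$
Put $\vartheta=R^{-100}$. Then $(a,a_1)(a',a_1')>\vartheta^{-2}$ has probability at most $4\vartheta$.

Place a cell in $V^+$ if, with probability at least $\vartheta$, the pair $(r_1,r_1')$ is an edge and the cell comes within $2x$ of $t(r_1,r_1')+\rho$ for some fraction $\rho$ with denominator at most $\vartheta^{-2}$. This selects $O(\vartheta^{-5})$ cells. Let $\alpha$ be the probability that $(r,r')$ is an edge with a witness outside these cells. Two applications of Cauchy--Schwarz show that all four pairs above are such edges with probability at least $\alpha^4$. By the construction, this probability is at most $5\vartheta$. Hence $\alpha\le2R^{-25}$. We finish by taking the union over all indices and laws, and adding $V$.
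\end{proof}

We record how exceptional events will be discarded. Let $r,r'$ be as in Lemma \ref{lem:mid}. For each $x$ let $\mathcal B_x$ be an event of probability at most $2R^{-20}$, which may involve further random primes. Then
\begin{equation}\label{discard}
\E\int\one_{\mathcal B_x}\,\Lk_r|F|\cdot\Lk_{r'}|f|\le2R^{-9}\|F\|\|f\| .
\end{equation}
Indeed, the integral of $\Lk_r|F|\cdot\Lk_{r'}|f|$ over the fibre at $x$ equals that of $A_{a'b}|F|\cdot A_{ab'}|f|$ over the fibre at $xaa'$. By \eqref{triv} it is at most $R\|F_{xr}\|_2\|f_{xr'}\|_2$. Now apply Cauchy--Schwarz, first in the primes, using the independence of $r$ and $r'$, and then in $x$.

\section{Lifting with cancellation}\label{sec:lift}

Keep the notation of Section \ref{sec:sparse}. Let $1\le T\le D/50$, let $z$ be complex with $|z|\le T$, and put $z_i:=zw_i$. Thus
$$
|z_i|\le1,\qquad\sum|z_i|\le T,\qquad\sum|z_i|^2\le2T^2/n .
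$$
The letter $\Lambda$ denotes a quantity, which may change from line to line, such that
\begin{equation}\label{Lambda}
0\le\log\Lambda\ll\frac{T^2}n+\frac nD(1+\eta\log L)+\sqrt{\eta n}\,\log L .
\end{equation}
Let $p_1,\dots,p_n$ be independent random primes, one from each class. Put
$$
p_S:=\prod_{i\in S}p_i,\qquad A^{(i)}:=\E A_{p_i},\qquad U^{(i)}:=\E U_{p_i},
$$
so that $U=\sum w_iU^{(i)}$.

\begin{lemma}\label{lem:block}
If $V$ is admissible and $I$ is a set of at most $D$ classes, then the operator
$$
\one_V\prod_{i\in I}\big(1+z_iA^{(i)}-\bar z_iU^{(i)}\big)\one_V
$$
has norm $\ll L^{O(\eta)}\exp(2\sum_{i\in I}|z_i|^2)$ on $L^2$.
\end{lemma}

\begin{proof}
The product is the expectation of $\prod_{i\in I}(1+z_iA_{p_i}-\bar z_iU_{p_i})$. Put $\Theta_i:=U_{p_i}A_{p_i}-1$. Then
$$
1+z_iA_{p_i}-\bar z_iU_{p_i}=\frac12\sum_{u,v\in\{0,1\}}K_i(u,v)U_{p_i}^uA_{p_i}^v-\frac12\Theta_i,
\qquad K_i:=\begin{pmatrix}1&2z_i\\-2\bar z_i&1\end{pmatrix}.
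$$
The matrix $K_i$ is $(1+4|z_i|^2)^{1/2}$ times a unitary matrix. Expand the product according to the set $E$ of indices at which $\Theta_i$ is chosen, and pair with functions $F,f$ supported on $V$.

The sets with $|E|>h$ give at most $5^D\le R$ terms $\prod_{i\in E}\Theta_i\cdot U_aA_b$, with $a,b\mid p_{I\setminus E}$ and coefficients of modulus at most $1$. Such a term connects $t\in V_x$ with $t'\in V_{xa/b}$ only if $at-bt'$ has order exactly $p_E$. By \eqref{triv}, the fibre over $x$ contributes at most $R\|F_x\|_2\|f_{xa/b}\|_2$. Lemma \ref{lem:coin}, applied with $x,a,b$ fixed, shows that these terms have total expectation $O(\|F\|\|f\|)$.

There are $L^{O(h)}$ sets with $|E|\le h$. For each of them, put $k=|I\setminus E|$ and $K=\bigotimes_{i\in I\setminus E}K_i$. Expanding the $\Theta_i$ writes the contribution of $E$ as an average, over $E'\subset E$, of
$$
\pm2^{-k}\sum_{S,S'\subset I\setminus E}K(S,S')\,\langle A_{p_{S\cup E'}}F,\,A_{p_{S'\cup E'}}f\rangle .
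$$
By \eqref{mono} this is at most $\|K\|\cdot\|A_{p_I}|F|\|\cdot\|A_{p_I}|f|\|$ in modulus. Lemma \ref{lem:ms} completes the proof.
\end{proof}

We shall need $n$ to be much larger than $D$, so we now combine several blocks.

\begin{lemma}\label{lem:prod}
Suppose that $V$ and $V^+$ are admissible, and that $f$ is supported on $V$. For a set $I$ of classes, expand
$$
\prod_{i\in I}\big(1+z_iA_{p_i}-\bar z_iU^{(i)}\big)f
$$
in powers $z^j\bar z^k$. Let $\mathcal Y$ be the sum of the terms with $(j,k)$ in a set that contains every pair with $j+k\le D'$ and no pair with $j+k>D$. Then
$$
\big\|\one_V\,\E|\mathcal Y|\big\|\le\Lambda(1+e^{9T-D'})\|f\|.
$$
\end{lemma}

\begin{proof}
Split $I$ into $B\le\lceil n/D\rceil$ blocks $I_1,\dots,I_B$ of size at most $D$. Write $A_{p_i}=A^{(i)}+\widetilde A_i$, and put $\widetilde A_S=\prod_{i\in S}\widetilde A_i$. The product becomes a combination of at most $4^n$ words $\widetilde A_SW_1\cdots W_Bf$. Here $W_s$ is a product of operators $A^{(i)}$ or $U^{(i)}$ with distinct $i\in I_s\setminus S$. The coefficients of the words of degree $k$ have total modulus at most $(3T)^k/k!$.

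The \emph{restriction} of a word is
$$
\widetilde A_S\,\one_{V^+}W_1\,\one_{V^+}W_2\cdots\one_{V^+}W_Bf .
$$
For a word of degree at most $D$, the expected modulus of the difference between the word and its restriction is at most $2^{|S|}$ times a sum of $B$ functions $\E\,\Lk_r\one_{(V^+)^c}\Lk_{r'}|f|$. In each of these, $r$ and $r'$ use disjoint classes. By Lemma \ref{lem:mid}, \eqref{discard} and duality, restricting all the words of $\mathcal Y$ costs $O(\|f\|)$ in $L^2(V)$.

Let $\mathcal Z$ be the sum, with their coefficients, of the restrictions of \emph{all} words with $|S|\le D$. Then
$$
\mathcal Z=\sum_{|S|\le D}\Big(\prod_{i\in S}z_i\Big)\widetilde A_Sg_S,
$$
where $g_S$ is not random and is supported on $V^+$. Applying Lemma \ref{lem:block} to $V^+$ and each block gives $\|g_S\|\le\Lambda\|f\|$. At each point, the random variables $\widetilde A_Sg_S$ are orthogonal for different $S$, and $\widetilde A_Sg_S$ is an orthogonal projection of $A_{p_S}g_S$. (This is Hoeffding's decomposition.) Hence Lemma \ref{lem:ms} gives
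$$
\E\|\mathcal Z\|^2\le\Lambda\prod_i(1+|z_i|^2)\,\|f\|^2\le\Lambda\|f\|^2 .
$$

Finally, by Lemma \ref{lem:ms} each restricted word in $\mathcal Z$ has expected norm at most $\Lambda\|f\|$. The words that do not belong to $\mathcal Y$ have degree greater than $D'$, and $\sum_{k>D'}(3T)^k/k!\le e^{9T-D'}$.
\end{proof}

The operator $A_d$ sums over all parents, so it may enlarge a supremum by a factor $d$. The next result keeps the cancellation of Lemma \ref{lem:prod} while selecting only one parent.

\begin{proposition}\label{prop:lift}
Let $V$ be $R$-sparse and lie over $e^{-L^2}\le x\le Y^{-20}$, where $e^{10n}\le R\le P^{\beta D}$. Let $F\in L^2$ be supported on $V$. There are linear functionals $\ell_j$ with
\begin{equation}\label{ell}
\ell_0(g)=\langle F,g\rangle,\qquad|\ell_j(g)|\le\frac1{j!}\|F\|_{2,1}\|g\|_{2,\infty},
\end{equation}
such that for all $f\in L^2$ supported on $V$ and all $|z|\le T$,
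\begin{equation}\label{lift}
\Big|\sum_{j\le D/3}\ \sum_{k\le2D/3}\frac{z^j(-\bar z)^k}{k!}\,\ell_j(U^kf)\Big|\le\Lambda\|F\|\|f\| .
\end{equation}
\end{proposition}

\begin{proof}
The sets $V$, $V^+$ and $(V^+)^+$ are admissible, and their values of $\eta$ are comparable. In this proof $h$ is the value belonging to $V^+$.

\emph{Choice of parents.} Fix $\omega\in V$ and $p_1,\dots,p_n$. A $p_S$-parent $\tau$ of $\omega$ has \emph{coordinates} $\tau_i=(p_S/p_i)\tau$ for $i\in S$, and $\tau_i$ is a $p_i$-parent of $\omega$. By the Chinese remainder theorem, every tuple of coordinates occurs exactly once.

A \emph{candidate} is a $p_S$-parent of $\omega$ that lies in $V^+$, with $|S|\le D$. Call it \emph{regular} if it differs from each other candidate in at most $h$ of their common coordinates. We define $\sigma_1,\dots,\sigma_n$ greedily. While some regular candidate has more than $\sqrt{hn}$ coordinates at which $\sigma$ is undefined, copy those coordinates into $\sigma$. Then complete $\sigma$ arbitrarily. If $h\ge1$ there are at most $\sqrt{n/h}$ rounds. It follows, also when $h=0$, that
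\begin{equation}\label{close}
\text{every regular candidate differs from $\sigma$ in at most }h_0:=2\sqrt{hn}\text{ coordinates.}
\end{equation}
Let $B_Sg(\omega)$ be the value of $g$ at the $p_S$-parent with coordinates $(\sigma_i)_{i\in S}$, and put
$$
\ell_j(g):=\sum_{|S|=j}\Big(\prod_{i\in S}w_i\Big)\E\langle F,B_Sg\rangle .
$$
Since $\sum w_i=1$, we have \eqref{ell}.

\emph{Irregular candidates are rare.} Fix $S$ with $|S|\le D$, and fix $y>0$. Suppose that some $\tau\in V_y^+$ is an irregular candidate for $(p_Sy,p_S\tau)$. Then there is a candidate $\tau'$, belonging to a set $S'$, such that the set $E'\subset S\cap S'$ of differing coordinates has $|E'|>h$. Put $a=p_{S\setminus S'}$ and $b=p_{S'\setminus S}$. Then $\tau'\in V^+_{ya/b}$, and $a\tau-b\tau'$ has order exactly $p_{E'}$. Apply Lemma \ref{lem:coin} to $V^+$ and sum over the at most $4^n$ pairs $S',E'$. We find that such a $\tau$ exists with probability at most $R^{-20}$.

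\emph{Expansion.} We regard $B_S$ as the sum over all $p_S$-parents, subject to the conditions $\tau_i=\sigma_i$. In the products below, $B_i$ stands for a sum over the $i$-th coordinate with the condition $\tau_i=\sigma_i$, $C_i$ for the same sum with $\tau_i\ne\sigma_i$, and $A_{p_i}$ for the sum with no condition. Thus $B_i=A_{p_i}-C_i$. These sums are always taken over parents of the starting point $\omega$; that is, they stand to the left of all the $U^{(i)}$.

The sum in \eqref{lift} is the part of the formal series
$$
\E\Big\langle F,\ \prod_{i\le n}(1+z_iB_i)\exp(-\bar z_iU^{(i)})\,f\Big\rangle
$$
with degree at most $D/3$ in $z$ and at most $2D/3$ in $\bar z$. Write the $i$-th factor as
$$
\big(1+z_iA_{p_i}-\bar z_iU^{(i)}\big)-z_iC_i+Q_i,
$$
where $Q_i$ consists of the terms of degree at least two. Expand, and let $E$ and $G$ be the sets of indices at which $-z_iC_i$ and $Q_i$ are chosen. In total at most $R$ monomials survive the truncation, and each has a coefficient of modulus at most $1$.

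Consider a monomial with $|E|>h_0$. Let $S\supset E$ be the set of $i\notin G$ at which it contains $A_{p_i}$ or $C_i$, and take the sum over $p_S$-parents first. The rest of the monomial is dominated by $\Lk_{r'}$ for a random ratio $r'$ that uses no class of $S$. Here a prime occurring both in some $B_i$ and in $U^{(i)}$ simply cancels from $r'$, because $B_i$ selects a single parent. By \eqref{close}, each $p_S$-parent that occurs is outside $V^+$ or is irregular. Lemma \ref{lem:mid} and the preceding step allow us to apply \eqref{discard} with $r=p_S$. All these monomials together contribute $O(\|F\|\|f\|)$.

Now fix $E$ with $|E|\le h_0$, fix $G$, and fix one monomial from each $Q_i$ with $i\in G$. Call these data $\mathfrak m$. Let $c_{\mathfrak m}$ be the resulting coefficient and $\deg\mathfrak m$ the resulting degree. The factors outside $E\cup G$ add up to a function $\mathcal Y$ as in Lemma \ref{lem:prod}, with $D'=D/3-\deg\mathfrak m$. The contribution of $\mathfrak m$ is $c_{\mathfrak m}\E\langle F,\mathcal X\mathcal Y\rangle$, where the random operator $\mathcal X$ satisfies $|\mathcal Xg|\le\Lk_r|g|$ and $r$ uses only the classes in $E\cup G$.

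By \eqref{discard} we may insert $\one_{V^+}$ between $\mathcal X$ and $\mathcal Y$, at a total cost of $O(\|F\|\|f\|)$. Although $\mathcal X$ depends on all the primes through $\sigma$, its majorant $\Lk_r$ is independent of $\mathcal Y$. Lemmas \ref{lem:ms} and \ref{lem:prod}, both applied to $V^+$, therefore give
$$
\big|\E\langle F,\mathcal X\one_{V^+}\mathcal Y\rangle\big|
\le\E\big\langle|F|,\Lk_r(\one_{V^+}\E|\mathcal Y|)\big\rangle
\le\Lambda\big(1+e^{9T-D/3+\deg\mathfrak m}\big)\|F\|\|f\| .
$$
Finally,
$$
\sum_{\mathfrak m}|c_{\mathfrak m}|\le\sum_{k\le h_0}\frac{T^k}{k!}\prod_i\big(1+O(|z_i|^2)\big)\le\Lambda,
\qquad
\sum_{\mathfrak m}|c_{\mathfrak m}|e^{\deg\mathfrak m}\le\prod_ie^{2e|z_i|}\le e^{6T}.
$$
Since $D\ge50T$, this proves \eqref{lift}.
\end{proof}

Replacing $z$ by $ze^{i\theta}$ and integrating against a character in $\theta$, we see that \eqref{lift} also holds when the sum is restricted to any one value of $j-k$.

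\section{Proof of Proposition \ref{prop:key}}\label{sec:key}

Put $M_l:=\tn{H_l}$. The following lemma takes the place of the convexity of $\log M_l$.

\begin{lemma}\label{lem:psi}
Let $1\le m\le l\le l_1$, and suppose that $M_l\ge L^{-11l}$. Let $T,D,n$ be as in Section \ref{sec:lift}, with
$$
3m\le D\le l_1,\qquad XP^{l-m}\ge2Y^{20},\qquad n+\beta^{-31}l\le\beta^{-90}D .
$$
For every $t_0>0$ there is a polynomial $\Psi$ such that $|\Psi(0)|\ge M_lt_0^m/(2\,m!)$ and
$$
|\Psi(z)|\le\Lambda e^{4\gamma T}\sum_{0\le i\le D}\frac{|t_0+2\Re z|^i}{i!}M_{l-m+i}\qquad(|z|\le T).
$$
Here $\Lambda$ satisfies \eqref{Lambda} with $\eta\ll\beta^{100}(n+\beta^{-31}l)$.
\end{lemma}

\begin{proof}
Choose an integer $R_0$ and an $R_0$-sparse set $V_*$ with $\|H_l\one_{V_*}\|\ge R_0^\gamma M_l/2$. Lemma \ref{lem:top} gives $\log R_0\ll\beta^{-31}l$. Let $F$ be the positive multiple of $\overline{H_l}\one_{V_*}$ with $\|F\|=R_0^{-\gamma}$. Then
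$$
\langle F,H_l\rangle\ge M_l/2,\qquad\|F\|_{2,1}\le R_0^{1/2-\gamma}.
$$
Put $R_1=\lceil e^{4T}\rceil R_0$. For $0\le i\le D$, \eqref{peaks} gives a decomposition $H_{l-m+i}=f_i+g_i$, with $f_i$ supported on an $R_1$-sparse set $V_i$, and
$$
\|f_i\|\le R_1^\gamma M_{l-m+i},\qquad\|g_i\|_{2,\infty}\ll R_1^{\gamma-1/2}M_{l-m+i}.
$$
We take all these sets to lie over the ranges \eqref{supp}. Proposition \ref{prop:lift} then applies to $V=V_*\cup\bigcup V_i$ with $R=\lceil e^{10n}\rceil R_0$. Define
$$
\Psi(z):=\sum_{j\le D/3}\frac{z^j(t_0+z)^{m+j}}{(m+j)!}\,\ell_j(H_{l+j}).
$$
The bound for $\Psi(0)$ is immediate. Since $t_0+z=(t_0+2\Re z)-\bar z$, the binomial theorem gives
$$
\Psi(z)=\sum_{0\le i\le D}\frac{(t_0+2\Re z)^i}{i!}\sum_{\substack{j\le D/3,\ k\le2D/3\\ j-k=i-m}}\frac{z^j(-\bar z)^k}{k!}\,\ell_j(U^kH_{l-m+i}).
$$
By \eqref{lift}, the function $f_i$ contributes at most $\Lambda(R_1/R_0)^\gamma M_{l-m+i}$ to the inner sum. By \eqref{ell}, the function $g_i$ contributes $O(e^{2T}(R_1/R_0)^{\gamma-1/2}M_{l-m+i})$. Both are at most $\Lambda e^{4\gamma T}M_{l-m+i}$.
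\end{proof}

\begin{lemma}\label{lem:decay}
For $0\le l\le2l_1$ we have $M_l\le\exp(\beta^{-16})\,\beta^l$.
\end{lemma}

\begin{proof}
Let $\psi(l):=l\log\beta-\sqrt\beta\,l\log l$, with $\psi(0)=0$. Choose $l\in[0,2l_1]$ to maximize $M_le^{-\psi(l)}$, and suppose that the maximum exceeds $\exp(\beta^{-16})$. The bound $M_l\ll L^{2l}$ shows that $l>\beta^{-15}$. If $l\ge l_1$, then Lemma \ref{lem:top} gives
$$
M_l\le\sup_RR^{-\gamma}\min\big(\sqrt R\,\|H_l\|_{2,\infty},\|H_l\|\big)\ll N^{-\gamma/15}L^{4l_1},
$$
which is smaller than $e^{\psi(l)}$. Hence $\beta^{-15}<l<l_1$.

Put $u=e^{\psi'(l)}\asymp\beta$ and $\kappa=\sqrt\beta/(4l)$. We have $\psi''\le-2\kappa$ on $(0,2l]$. By maximality, for $|k|\le l$ and every real $s$,
\begin{equation}\label{tangent}
M_{l+k}\le M_lu^ke^{-\kappa k^2}\le M_l(ue^s)^ke^{s^2/(4\kappa)} .
\end{equation}
Apply Lemma \ref{lem:psi} with
$$
m=\lfloor\beta^4l\rfloor,\qquad t_0=m/u,\qquad T=t_0/2,\qquad D=\lfloor\beta^2l\rfloor,\qquad n=\lfloor\beta^{-3}l\rfloor .
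$$
Its hypotheses hold. We have $T\asymp\beta^3l$ and $\eta\ll\beta^{69}l$, so $\log(\Lambda e^{4\gamma T})\ll\beta^9l$. For $z=Te^{i\theta}$, \eqref{tangent} now gives
$$
\log|\Psi(z)|\le\log(M_lu^{-m})+m(1+\cos\theta)e^s-ms+\frac{s^2}{4\kappa}+O(\beta^9l).
$$
Take $s=-2\kappa m\cos\theta$ and average over $\theta$. Since $\log|\Psi|$ is subharmonic,
$$
\log\frac{M_lt_0^m}{2\,m!}\le\log(M_lu^{-m})+m-\frac{\kappa m^2}2+O(\kappa^2m^3+\beta^9l).
$$
As $t_0u=m$, Stirling's formula reduces this to $\kappa m^2\ll\beta^9l$. But $\kappa m^2\asymp\beta^{17/2}l$, which is a contradiction for large $N$.
\end{proof}

We can now prove Proposition \ref{prop:key}. We may assume that $M_1\ge L^{-11}$. Apply Lemma \ref{lem:psi} with
$$
m=l=1,\qquad t_0=1/\beta,\qquad T=\beta^{-17},\qquad D=n=\lfloor\beta^{-34}\rfloor .
$$
Now $\eta\ll\beta^{66}$, so $\Lambda e^{4\gamma T}\ll1$. Put $M=M_0+L^{-10}$, and consider the half-disc
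$$
|z+t_0/2|\le T/2,\qquad\Re z\ge-t_0/2 .
$$
On its diameter $t_0+2\Re z=0$, so $\Psi\ll M$ there. On its arc $0\le t_0+2\Re z\le T$, so Lemma \ref{lem:decay} gives $\Psi\ll\exp(\beta^{-16}+\beta T)\le Me^{3\beta T}$. The harmonic measure of the arc, seen from $z=0$, is $O(t_0/T)$. Therefore
$$
M_1t_0/2\le|\Psi(0)|\ll Me^{O(\beta t_0)}\ll M,
$$
which is the required estimate. \qed

\section{One scale of the discrepancy}\label{sec:sieve}

Let $\mu$ be flat and let $\exp(\beta^{-150})\le J\le N$. Put $y_0=\exp(\beta^{-100})$, and let $y_1$ be the largest number of the form $2^iy_0$ not exceeding $J^{\beta^{40}}$. Write $\omega_J(m)$ for the number of primes in $(y_0,y_1]$ that divide $m$, and put
$$
\varrho_J:=\frac{\log y_0}{\log y_1},\qquad\text{so that}\qquad\frac1L\le\varrho_J\ll\frac{\beta^{-140}}{\log J}.
$$
The reciprocals of these primes have sum at most $\log L$. By the sieve, for $Z\ge y_1$ there are $O(\varrho_JZ)$ integers $m\le Z$ with $\omega_J(m)=0$. Define
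$$
\mathcal S_{J,k}(\mu;x):=\sup_t\Big|\sum_{\omega_J(j)\ge k}\frac{\phi(jx/J)}j\,\widehat\mu(jx)\,e(-jt)\Big| .
$$

\begin{lemma}\label{lem:scale}
There is an absolute constant $C$ such that, for $0\le k\le1/\beta$,
$$
\|\mathcal S_{J,k}(\mu;\cdot)\|_{L^2[1,2]}\ll\varrho_J(C/\log L)^k+L^{-9}.
$$
\end{lemma}

\begin{proof}
Let $G_{k,X}$ be the function \eqref{defH} with $b_m=\one_{\omega_J(m)=k}$. For $k\le1/\beta$, let $g_k$ be the supremum of $\tn{G_{k,X}}$ over
$$
\tfrac12J(4y_1)^{k-1/\beta}\le X\le J .
$$
All these $X$ exceed $\sqrt J$.

We first show that $g_0\ll\varrho_J$. By \eqref{L2H}, the values $R>\sqrt{y_0}$ in the definition of the norm contribute $O(y_0^{-\gamma/2})$, which suffices. So let $R\le\sqrt{y_0}$. Take upper bound sieve weights $\xi_d$ for the primes in $(y_0,y_1]$, supported on $d\le y_1^{10}$, with $|\xi_d|\le1$ and $\sum\xi_d/d\ll\varrho_J$ (see \cite[Chapter 6]{IK}). For $x\asymp1/X$ put $\nu(m)=\Upsilon(mx)\sum_{d\mid m}\xi_d$. This is nonnegative, and it is at least $1$ for each $m$ that occurs in $G_{0,X}(x,\cdot)$. Poisson summation gives
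$$
\sum_{m\in\Z}\nu(m)e(m\theta)=\frac1x\sum_d\frac{\xi_d}d\sum_{a\in\Z}\widehat\Upsilon\Big(\frac{a/d-\theta}x\Big).
$$
At most one rational $a/d$ contributes. If it is an integer, the sum is $O(\varrho_J/x)$. Otherwise its denominator exceeds $y_0$, and the sum is $O(L/(xy_0))$. By duality and Schur's test, as in the Hal\'asz--Montgomery inequality, any $R$ points $t_i$ spaced at least $x/2$ apart satisfy
$$
\sum_i|G_{0,X}(x,t_i)|^2\ll\frac{\varrho_J+RL/y_0}x\sum_{\substack{X/4\le m\le4X\\ \omega_J(m)=0}}\frac{\phi(mx)^2|\widehat\mu(Jmx)|^2}{m^2}.
$$
Slide the points across their cells and integrate in $x$. By \eqref{mv} we obtain $\|G_{0,X}\one_V\|^2\ll\varrho_J^2$ for every $R$-sparse $V$, as claimed.

Next let $k\ge1$. Unless $j$ is divisible by the square of a prime exceeding $y_0$, we have
$$
\one_{\omega_J(j)=k}=\frac1k\sum_{\substack{j=pm\\ y_0<p\le y_1}}\one_{\omega_J(m)=k-1}.
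$$
Both sides always lie in $[0,1]$, so by \eqref{L2H} the exceptions contribute $O(y_0^{-1/2})$ to the norm. Split the primes into ranges $(P,2P]$. On the support of $\phi(Xx)$ we have $\sum_{i=-2}^1\phi(2^iXpx/P)=1$. Hence, apart from the exceptions, $G_{k,X}$ equals
$$
\frac{\phi(Xx)}k\sum_P\Big(\sum_{P<p\le2P}\frac1p\Big)\sum_{i=-2}^1UG_{k-1,\,2^iX/P}.
$$
Proposition \ref{prop:key} applies to every term. Since $\beta\log L=1/\log L$, it gives
$$
g_k\le\frac C{\log L}\,(g_{k-1}+L^{-10}),\qquad\text{whence}\qquad g_k\ll\varrho_J(C/\log L)^k+L^{-10}.
$$

At most $4X(\log L)^k/k!$ integers $m\le4X$ have $\omega_J(m)\ge k$. So by \eqref{L2H}, those with $\omega_J(m)>1/\beta$ contribute $O(L^{-10})$. Finally $\phi(x)+\phi(x/2)=1$ on $[1,2]$. We therefore obtain the lemma by evaluating $G_{k,J}+G_{k,J/2}$ at $(x/J,t)$, using \eqref{peaks}, and summing over $k$.
\end{proof}

\section{Proof of Theorems \ref{thm:gal} and \ref{thm:max}}

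Multiplying the frequencies by a fixed positive constant changes $\sum\mu_i^2$ by a bounded factor, and $\sum\mu_i^2\asymp\sum_{|\lambda_k-\lambda_l|\le1}c_kc_l$. We may therefore assume that $[a,b]=[1,2]$, and normalize $\mu$ so that $\sum\mu_i^2=1$.

Let $N_0$ be a large constant and put $N_s=N_0^{(10/9)^s}$. The unit intervals with $\mu_i>N_0^{-9/20}$ or $\mu_i\le1/N$ have total mass $O(1)$ and may be ignored. The others fall into $O(\log\log N)$ families
\begin{equation}\label{family}
N_s^{-1/2}<\mu_i\le N_s^{-9/20},\qquad N_s\le N^3 .
\end{equation}
The restriction of $\mu$ to such a family is flat with parameter $N_s$. By the triangle inequality it suffices to treat one family. From now on we write $N$ for $N_s$ and $\mu$ for the restriction.

Let $\Phi(y)=\sum_{i\ge0}\phi(2^iy)$, which equals $1$ on $(0,1]$. For $1\le x\le2$,
$$
\{\theta\}-\frac12=-\sum_{j\ge1}\Phi(jx/N)\frac{\sin2\pi j\theta}{\pi j}+O\big((1+N|\theta|_\T)^{-2}\big),
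$$
because the series is the convolution of the left side with an even Schwartz kernel of integral $1$ and width $x/N$. For a half-open arc $I$, the function $\one_I-|I|$ is a difference of two translates of the left side. Hence, for every measure $0\le\mu'\le\mu$,
\begin{equation}\label{fourier}
\Delta_{\mu'}(x)\ll Q(x)+\sum_{j\le2\exp(\beta^{-150})}\frac{|\widehat{\mu'}(jx)|}j+\sum_J\mathcal S_{J,0}(\mu';x).
\end{equation}
Here $J$ runs over the numbers $2^{-i}N\ge\exp(\beta^{-150})$ with $i\ge0$, and
$$
Q(x)^2:=(\mu\times\mu)\{(\lambda,\lambda'):|(\lambda-\lambda')x|_\T\le1/N\}.
$$
Treating the pairs with $|\lambda-\lambda'|\le1$ separately gives $\int_1^2Q^2\ll1+\mu(\mathbb R)^2/N\ll1$.

Take $\mu'=\mu$. Since $\sum_J\varrho_J\ll\beta^{-141}$, \eqref{mv} and Lemma \ref{lem:scale} give
$$
\|\Delta_\mu\|_{L^2[1,2]}\ll\beta^{-150}=(\log\log N)^{300}.
$$
This proves Theorem \ref{thm:gal}.

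For Theorem \ref{thm:max}, arrange the intervals of the family into consecutive groups of $\lceil N^{1/4}\rceil$. By \eqref{family}, part of a group has mass at most $1$. We therefore need only the maximum over the restrictions $\mu'$ of $\mu$ to initial unions of complete groups. For these,
\begin{equation}\label{carleson}
\int_1^2\max_{\mu'}|\widehat{\mu'}(jx)|^2dx\ll1\qquad(j\ge1).
\end{equation}
To see this, treat the intervals $[i,i+1)$ with $i$ even and with $i$ odd separately. Take a Schwartz function $g$ with spectrum in $(-\frac12,\frac12)$ and $|g|\ge1$ on $[1,2]$. Then $g(x)\widehat{\mu'}(jx)$ is a partial Fourier integral of $g(x)\widehat\mu(jx)$, which has bounded $L^2(\mathbb R)$ norm. So \eqref{carleson} follows from the Carleson--Hunt maximal inequality \cite{Carleson,Hunt}, in its form for Fourier integrals.

Let $k_0=\lceil10\log L/\log\log L\rceil$. Factoring out the primes in $(y_0,y_1]$ and sieving the cofactor gives
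$$
\sum_{\substack{J/4\le j\le2J\\ \omega_J(j)<k_0}}\frac1j\ll\frac1{y_0}+\varrho_J\sum_{k<k_0}\frac{(\log L)^k}{k!}\ll_\varepsilon\varrho_JL^\varepsilon .
$$
By \eqref{carleson}, these $j$ and the first two terms of \eqref{fourier} contribute $O(L^{2\varepsilon})$ to the norm of $\max_{\mu'}\Delta_{\mu'}$.

It remains to treat $\sum_J\mathcal S_{J,k_0}(\mu';x)$. Let $\nu$ be the restriction of $\mu$ to a nonempty union of complete groups, and put $\|\nu\|^2=\sum\nu_i^2$. By \eqref{family},
$$
\max\nu_i/\|\nu\|\le N^{-9/20+3/8}\le N^{-1/20}.
$$
So $\nu/\|\nu\|$ is flat, and Lemma \ref{lem:scale} bounds the norm of $\mathcal S_{J,k_0}(\nu;\cdot)$ by $O(L^{-9}\|\nu\|)$. Every $\mu'$ is a sum of dyadic blocks of groups, with at most one block of each of $O(L)$ lengths. Hence
$$
\max_{\mu'}\mathcal S_{J,k_0}(\mu';x)\le\sum_{\text{lengths}}\Big(\sum_{\text{blocks }\nu}\mathcal S_{J,k_0}(\nu;x)^2\Big)^{1/2}.
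$$
For each length $\sum\|\nu\|^2\le1$, so the right side has norm $O(L^{-8})$. There are $O(L)$ values of $J$, and Theorem \ref{thm:max} follows. \qed

\section{Proof of Theorem \ref{thm:ae} and the corollaries}

Note that $N\le\En_N\le N^2$. Let $N_i$ be the largest $N$ with $\En_N\le2^i$, so that $\log N_i\le i$. By Theorem \ref{thm:max}, the set of $x\in[a,b]$ with
$$
\max_{M\le N_i}\Delta_M(x)>2^{i/2}i^{1/2+\varepsilon}
$$
has measure $O(i^{-1-\varepsilon})$. By the Borel--Cantelli lemma, almost every $x$ lies in only finitely many of these sets. Given $N$, choose $i$ with $2^{i-1}<\En_N\le2^i$. Then $N\le N_i$ and $i\ll\log N$. Since $a,b$ are arbitrary and $\Delta_N(-x)=\Delta_N(x)$, this proves Theorem \ref{thm:ae}.

Corollary \ref{cor:gaps} is the case $\En_N\ll N$, combined with the example in \cite{BP}. For Corollary \ref{cor:bv}, split $(c_k)$ into four nonnegative sequences, and apply Koksma's inequality and Theorem \ref{thm:gal} to each. \qed

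\section{Discussion of the role of $L$-functions}

The remarks in this section are not used in the proofs. For integer frequencies, dilations by different primes behave like independent rotations. This is why a random Euler product governs \eqref{gal} in \cite{LR}. Real frequencies can lie in a geometric progression with ratio close to $1$. In that case $\widehat\mu(y)$ resembles a combination of functions $y^{i\tau}$, on which $U$ acts as multiplication by $\sum\pi(p)p^{i\tau}$. Our argument therefore meets the actual $L$-functions rather than their random model.

The value $7/8$ plays no special part. After a change of constants in Lemma \ref{lem:W}, any fixed zero-free half-plane $\Re s>1-\delta$ for all Dirichlet $L$-functions would serve. We do not know whether such an input can be avoided, or whether Theorem \ref{thm:gal} holds with $C=2$.

\end{document}
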